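\documentclass[reqno,a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\rm(\roman*)}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\kk}{\mathrm{k}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
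\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\parindent0mm

\title[Exceptional sequences and rationality]
{Cyclic strong exceptional sequences of line bundles force rationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth projective variety in characteristic zero with a full cyclic strong exceptional sequence of line bundles is rational. This establishes Orlov's rationality conjecture for such sequences in every dimension. More generally, an $n$-dimensional variety is rational as soon as its diagonal has a resolution of length $n$ by external products of line bundles, and it then carries an anticanonical divisor with a toric model. We also show that a graded Gorenstein singularity with a splitting noncommutative crepant resolution has a rational function field.
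\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Intro}
Let $X$ be a smooth projective, geometrically integral variety of dimension $n$ over a field $\kk$ of characteristic $0$, and let $\CD(X)$ be its bounded derived category. Objects $E_1,\ldots,E_r$ of $\CD(X)$ form an {\em exceptional sequence} if
\[
\RHom(E_i,E_i)=\kk\quad\mbox{and}\quad\RHom(E_j,E_i)=0\ \mbox{ for }i<j.
\]
The sequence is {\em full} if it generates $\CD(X)$, and {\em strong} if all $\RHom(E_i,E_j)$ lie in degree $0$. We extend it by $E_{i+r}:=E_i\otimes\omega_X^{-1}$ and call it {\em cyclic strong} if any $r$ consecutive terms form a strong exceptional sequence~\cite{HP,BF}. The basic example is Beilinson's sequence $\CO,\ldots,\CO(n)$ on $\P^n$~\cite{Bei}.

\medskip

Orlov conjectured that a variety with a full exceptional sequence is rational. For complex surfaces, this was proved for strong sequences of line bundles by Brown and Shipman~\cite{BS}. Lin and Zhang treated arbitrary sequences of line bundles on surfaces, and also sequences with at most three blocks~\cite{LZ1,LZ2}. In any dimension, a full sequence of $n+1$ line bundles characterises $\P^n$~\cite{Vial}.

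\medskip

Recently, Lin, Zhang and Zhang disproved the conjecture in all dimensions $n\geq4$, even for strong sequences of vector bundles on weak Fano varieties~\cite[Corollary 1.6]{LZZ}. They ask whether it survives for sequences of line bundles~\cite[Question 1.12(b)]{LZZ}, and confirm this for threefolds of Picard number at most two and for Fano fourfolds of Picard number one. In arbitrary dimension they show, extending work of Tomonaga~\cite{Tom}, that a full cyclic strong sequence makes $X$ weak Fano and hence rationally connected~\cite[Theorem B.1]{LZZ}.

\medskip

We answer their question for cyclic strong sequences, with no restriction on the dimension or the Picard number. Call an object of $\CD(X)$ {\em thin} if each of its cohomology sheaves has rank at most one. Line bundles, ideal sheaves and torsion sheaves are thin.

\medskip

{\bf Theorem A.}
{\em The variety $X$ is rational over $\kk$ if it has one of the following.
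\begin{enumerate}
\item A full cyclic strong exceptional sequence of thin objects.
\item A full exceptional sequence of thin objects which splits into $n+1$ consecutive blocks of mutually orthogonal objects.
\item A tilting object $T$ which is a direct sum of thin objects and satisfies $\Ext^i(T,T\otimes\omega_X^{-1})=0$ for all $i>0$.
\end{enumerate}}

\smallskip

In particular, $X$ has a $\kk$-point. By Ballard and Favero~\cite{BF}, the vanishing in (iii) means that $T$ has generation time $n$. We do not settle the question of~\cite{LZZ} for sequences of line bundles which satisfy none of these conditions, cf.\ Remark~\ref{rem:Limits}.

\medskip

Each of the three hypotheses allows us to build the diagonal from external products of thin objects with $n$ cones. We call such a construction a {\em Beilinson tower}, see Definition~\ref{def:Tower}. A resolution of $\CO_\Delta$ of length $n$ by direct sums of external products of line bundles is an example. Theorem~A is then a special case of the following result, which involves no exceptional objects.

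\medskip

{\bf Theorem B.}
{\em If $X$ has a Beilinson tower, then $\kk(X)=\kk(u_1,\ldots,u_n)$ for rational functions $u_i$ such that the form
\[
\frac{du_1}{u_1}\wedge\cdots\wedge\frac{du_n}{u_n}
\]
has no zeros on $X$.}

\smallskip

The polar divisor $D$ of this form is therefore anticanonical, and $(X,D)$ is crepant birational to $\P^n$ with its coordinate hyperplanes. In other words, $(X,D)$ has a toric model. For curves, rationality holds even without thinness by a theorem of Olander~\cite{Ola}.

\smallskip

The proof has two parts. First, the $n$-th power of the Atiyah class of the diagonal, computed on the tower, expresses a volume form as a sum of Jacobians of sections of line bundles. Second, an identity of this kind survives the minimal model programme. On a Mori fibre space it forces the generic fibre to contain a split torus, and it descends to the base.

\medskip

The method also applies to singularities. A {\em noncommutative crepant resolution} of a normal Gorenstein domain $R$ is an algebra $\End_R(M)$, with $M\neq0$ reflexive, which is maximal Cohen--Macaulay over $R$ and has finite global dimension~\cite{VdB}. It is {\em splitting} if $M$ is a direct sum of modules of rank one~\cite{IN}.

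\medskip

{\bf Theorem C.}
{\em Let $\kk$ be algebraically closed, and let $R=\bigoplus_{i\geq0}R_i$ be a finitely generated normal Gorenstein domain with $R_0=\kk$ and $\dim R\geq2$. If $R$ has a splitting noncommutative crepant resolution, then $\Proj R$ and $\Spec R$ are rational varieties.}

\subsubsection*{Plan of the paper}
Section~\ref{sec:Prelim} reduces Theorem~A to Theorem~B and recalls what we need from the minimal model programme. Section~\ref{sec:Jac} introduces Jacobian decompositions, and Section~\ref{sec:Atiyah} constructs one from a Beilinson tower. In Section~\ref{sec:MFS} we study them on Mori fibre spaces and prove Theorem~B. Theorem~C is proved in Section~\ref{sec:NCCR}.

\section{Preliminaries}
\label{sec:Prelim}
From now on, a {\em variety} is normal, quasi-projective and geometrically integral, and its only invertible regular functions are the constants. Divisors are Weil divisors. Prime divisors, class groups and $\Q$-factoriality refer to the given ground field, not to its algebraic closure.

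\subsection{Beilinson towers}

\begin{definition}
\label{def:Tower}
Let $X$ be a smooth variety of dimension $n$. A {\em Beilinson tower} is a sequence of morphisms
\[
0=C_{-1}\to C_0\to C_1\to\cdots\to C_n
\]
in $\CD(X\times X)$ such that $\CO_\Delta$ is a direct summand of $C_n$, and the cone $Q_i$ of $C_{i-1}\to C_i$ is a finite direct sum of objects $E'\boxtimes E$ with $E'$ and $E$ thin.
\end{definition}

Note that shifts and derived duals of thin objects are thin.

\begin{proposition}
\label{prop:SeqTower}
In each of the three cases of Theorem~A, $X$ has a Beilinson tower.
\end{proposition}

\begin{proof}
Let $T$ be a classical generator of $\CD(X)$ with derived endomorphism algebra $\CA$. Then $\CD(X\times X)$ is equivalent to the category of perfect $\CA$-bimodules. The free bimodule of rank one corresponds to $T^\vee\boxtimes T$ and the diagonal bimodule to $\CO_\Delta$, cf.~\cite{BF}.

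\medskip

(ii) Take $T=\bigoplus E_i$. Up to quasi-isomorphism, $\CA=S\oplus\CJ$, where $S=\kk^r$ and $\CJ$ is the sum of the complexes $\RHom(E_i,E_j)$ with $E_i$ in an earlier block than $E_j$. Since $\CJ^{\otimes_S(n+1)}=0$, the bar resolution of $\CA$ has only the terms
\[
\CA\otimes_S\CJ^{\otimes_Si}\otimes_S\CA,\qquad0\leq i\leq n.
\]
Each of them corresponds to a finite direct sum of shifts of objects $E_a^\vee\boxtimes E_b$.

\medskip

(iii) Here $\CA$ is an ordinary algebra, and it has finite projective dimension as a bimodule. By duality for the diagonal embedding,
\[
\Ext^i_{\CA^e}(\CA,\CA^e)=\Ext^i(\CO_\Delta,T^\vee\boxtimes T)=\Ext^{i-n}(T,T\otimes\omega_X^{-1}).
\]
This vanishes for $i>n$, so $\CA$ has a projective bimodule resolution of length $n$; this is the argument of~\cite{BF,BH}. Adding complementary projective summands with zero differential, we exhibit the resolution as a direct summand of a complex of free bimodules of length $n$.

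\medskip

(i) We reduce this case to (iii), cf.\ also~\cite[Section 1.7]{LZZ}. Let $\CU_i$ be the smallest subcategory which contains $E_i,\ldots,E_{i+r-1}$ and is closed under extensions, direct summands and the shift $[1]$. Put $T'=E_{i+1}\oplus\cdots\oplus E_{i+r-1}$. By fullness, the left mutation of $E_{i+r}$ through these objects is $E_{i+r}\otimes\omega_X[n]=E_i[n]$~\cite{Bon}. We thus have a triangle
\[
\RHom(T',E_{i+r})\otimes^{\mathrm L}_{\End(T')}T'\to E_{i+r}\to E_i[n].
\]
By assumption, $\RHom(T',E_{i+r})$ is a module over the directed algebra $\End(T')$, so it has a finite projective resolution. Hence the left-hand term lies in $\CU_i$, and so does $E_{i+r}$. It follows that $\CU_{i+1}\subseteq\CU_i$ for all $i$. For $T=E_1\oplus\cdots\oplus E_r$ we obtain $T\otimes\omega_X^{-1}\in\CU_1$, and $\Ext^j(T,-)$ vanishes on $\CU_1$ for $j>0$.
\end{proof}

\begin{example}
Every smooth projective toric variety has a Beilinson tower, by Hanlon, Hicks and Lazarev~\cite{HHL}. Proposition~\ref{prop:SeqTower} gives non-toric examples over algebraically closed fields. It applies to del Pezzo surfaces of degree at least three~\cite{HP}, and to the varieties $\P(\Omega_{\P^\ell})$, which have a tilting sum of line bundles of generation time $2\ell-1$~\cite[Section 7]{AHW}.
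\end{example}

\subsection{Mori fibre spaces}
A birational map of projective varieties is a {\em birational contraction} if its inverse contracts no divisor. Given a surjective morphism $\pi\colon X\to Z$, a prime divisor of $X$ is {\em horizontal} if it dominates $Z$, and {\em vertical} otherwise.

\begin{theorem}
\label{thm:MMP}
Let $X_0$ be a projective $\Q$-factorial klt variety whose canonical class is not pseudo-effective. Then there are a birational contraction $X_0\dashrightarrow X$ and a morphism $\pi\colon X\to Z$ with $\pi_*\CO_X=\CO_Z$ and $\dim Z<\dim X$ such that
\begin{enumerate}
\item $X$ and $Z$ are projective, $\Q$-factorial and klt;
\item there is a linear form $w\colon\Cl(X)_\Q\to\Q$ with kernel $\pi^*\Cl(Z)_\Q$ which is positive on $-K_X$ and on every horizontal prime divisor.
\end{enumerate}
\end{theorem}

The Mori fibre space $\pi$ exists by~\cite[Corollary 1.3.3]{BCHM}; for non-closed fields see~\cite{LM}. The form $w$ is the degree on a curve in a fibre. Its kernel and the $\Q$-factoriality of $Z$ come from the contraction theorem~\cite[Theorem 3.7 and Proposition 3.36]{KM}. By~\cite[Theorem 0.2]{Amb}, $Z$ admits a klt boundary over $\bar\kk$. Since $K_Z$ is $\Q$-Cartier, $Z$ is klt.

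\begin{remark}
\label{rem:Vertical}
Every prime divisor $Q$ of $Z$ is dominated by a component of $\pi^*Q$. Conversely, let $P$ be a vertical prime divisor. Then $w(P)=0$, so a multiple of $P$ has the form $\dv g+\pi^*B$. The function $g$ has no zeros or poles on the generic fibre and thus lies in $\kk(Z)$. Hence $P$ is itself a pullback, and therefore $P=\frac1e\pi^*Q$ for a prime divisor $Q$ and an integer $e\geq1$. In particular, the generic fibre $Y$ of $\pi$ satisfies $\Cl(Y)_\Q\cong\Q$ via $w$.
\end{remark}

\section{Jacobian decompositions}
\label{sec:Jac}
In this section, $X$ is a variety of dimension $n$ with function field $K$. We write $\Omega_K$ for $\Omega_{K/\kk}$ and $\dlog f$ for $df/f$.

\subsection{The Euler space}
As the units on $X$ are constant, $\dlog f$ only depends on $\dv f$. We put
\[
\CE_X:=\big(\Omega_K\oplus(K\otimes_\Z\Div X)\big)\big/\big\langle\dlog f-1\otimes\dv f\mid f\in K^*\big\rangle_K
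\]
and denote by $[D]\in\CE_X$ the class of a $\Q$-divisor $D$. Thus $[\dv f]=\dlog f$, and there is an exact sequence
\begin{equation}
\label{eq:Euler}
0\to\Omega_K\to\CE_X\to K\otimes_\Z\Cl(X)\to0.
\end{equation}
This is a generic version of Jaczewski's generalised Euler sequence~\cite{Jac}.

\medskip

Choosing divisors whose classes form a basis of $\Cl(X)_\Q$, we identify $\bigwedge^\bullet\CE_X$ with $\Omega^\bullet_K\otimes_\Q\bigwedge^\bullet\Cl(X)_\Q$. The de Rham differential on the first factor defines a derivation $d$ of $\bigwedge^\bullet\CE_X$. Each $[D]$ is a rational combination of the chosen divisors and of forms $\dlog f$, so
\[
d[D]=0\quad\mbox{for all }D.
\]

\subsection{Multivectors}
A {\em multivector} is a nonzero $K$-linear map $\nu\colon\Omega^n_K\to K$. Its divisor
\[
\dv\nu:=\dv\nu(\omega)-\dv\omega
\]
is anticanonical and independent of the form $0\neq\omega\in\Omega^n_K$. We call $\nu$ {\em regular} if $\dv\nu\geq0$.

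\begin{definition}
A {\em Jacobian decomposition} of $X$ is an identity
\begin{equation}
\label{eq:Jac}
\omega=\sum_c\nu_c(\omega)\,[D_{c,1}]\wedge\cdots\wedge[D_{c,n}]\qquad\mbox{for all }\omega\in\Omega^n_K
\end{equation}
in $\bigwedge^n\CE_X$, where the sum is finite, each $\nu_c$ is a regular multivector, and $D_{c,1},\ldots,D_{c,n}$ are distinct prime components of $\dv\nu_c$.
\end{definition}

\begin{example}
On $\P^1$ with coordinate $u$, the multivector $\nu=u\,\partial/\partial u$ vanishes at $0$ and $\infty$, and $\omega=\nu(\omega)[0]-\nu(\omega)[\infty]$.
\end{example}

\begin{lemma}
\label{lem:Basic}
Let $X$ be a projective variety with a Jacobian decomposition~\eqref{eq:Jac}.
\begin{enumerate}
\item If $n\geq1$, then $K_X$ is not pseudo-effective.
\item If $X\dashrightarrow X'$ is a birational contraction, then $X'$ has a Jacobian decomposition whose multivectors are among the $\nu_c$.
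\item For $0\neq\omega\in\Omega_K^n$ we have
\begin{equation}
\label{eq:Derived}
-[\dv\omega]\wedge\omega=\sum_sa_s\,\nu_s(\omega)\,[P_{s,0}]\wedge\cdots\wedge[P_{s,n}],
\end{equation}
where the $a_s$ are nonzero integers, each $\nu_s$ is one of the $\nu_c$, and $P_{s,0},\ldots,P_{s,n}$ are distinct prime components of $\dv\nu_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The anticanonical divisors $\dv\nu_c$ are effective and nonzero.

\medskip

(ii) The pushforward $\Div X\to\Div X'$ respects the divisors of functions, forms and multivectors. It induces a map $\CE_X\to\CE_{X'}$ which is the identity on $\Omega_K$. Apply this map to~\eqref{eq:Jac} and drop the terms in which some $D_{c,i}$ is contracted.

\medskip

(iii) We have $d\omega=0$ and $d(\nu_c(\omega))=\nu_c(\omega)\big([\dv\nu_c]+[\dv\omega]\big)$. Applying $d$ to~\eqref{eq:Jac} therefore gives
\[
0=[\dv\omega]\wedge\omega+\sum_c\nu_c(\omega)\,[\dv\nu_c]\wedge[D_{c,1}]\wedge\cdots\wedge[D_{c,n}].
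\]
Now expand $\dv\nu_c$ into its prime components.
\end{proof}

The next lemma lets us pass regular multivectors down to the base of a fibration.

\begin{lemma}
\label{lem:Descent}
Let $X\dashrightarrow Z$ be dominant of relative dimension $m$, and let $u_1,\ldots,u_m\in K^*$. Let $\nu$ and $\mu$ be multivectors on $X$ and $Z$ with
\[
\mu(\eta)=\nu(\dlog u_1\wedge\cdots\wedge\dlog u_m\wedge\eta)
\]
for all top forms $\eta$ on $Z$. Let $P\subset X$ be a prime divisor dominating a prime divisor $Q\subset Z$. If $\ord_P\nu\geq0$, then $\ord_Q\mu\geq0$. If $\ord_P\nu\geq1$, then $\ord_Q\mu\geq1$.
\end{lemma}

\begin{proof}
Take local coordinates $t,z_2,\ldots,z_{n-m}$ at the generic point of $Q=\{t=0\}$, and put $\eta=\dlog t\wedge dz_2\wedge\cdots\wedge dz_{n-m}$. The argument of $\nu$ is then a product of one-forms with at most logarithmic poles along $P$, so it has at most a simple pole there. With $e=\ord_Pt\geq1$ we get
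\[
e\,(\ord_Q\mu-1)\geq\ord_P\nu-1.\qedhere
\]
\end{proof}

\section{The Atiyah class of the diagonal}
\label{sec:Atiyah}
We compute the top power of the Atiyah class of $\CO_\Delta$ in two ways. The description of these powers by products of derivatives of differentials goes back to Ang\'eniol and Lejeune-Jalabert~\cite{ALJ}; see also~\cite{BuF}.

\begin{proposition}
\label{prop:TowerJac}
A smooth variety with a Beilinson tower has a Jacobian decomposition.
\end{proposition}

\begin{proof}
Let $A$ be the local ring of $X\times X$ at the generic point of the diagonal. It is a localisation of $K\otimes_\kk K$, and it is regular of dimension $n$ with residue field $K$. We let $K$ act on $A$ through the second factor and consider the derivation
\[
\partial\colon A\to A\otimes_K\CE_X,\qquad a\otimes b\mapsto(a\otimes1)\otimes db.
\]
Let $(V,\delta)$ be a bounded complex of finitely generated free $A$-modules. Choose a $\partial$-connection $\nabla\colon V\to V\otimes_K\CE_X$ on the underlying graded module. The commutator $[\nabla,\delta]$ is an $A$-linear morphism of complexes $V\to V\otimes_K\CE_X[1]$. Its $n$-th power, followed by the exterior product, is a morphism
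\[
\textstyle\at^n_V\colon V\to V\otimes_K\bigwedge^n\CE_X[n].
\]
Up to homotopy, $\at^n_V$ is independent of $\nabla$ and natural in $V$. Indeed, for a morphism of complexes $f$, the commutator $[\nabla,f]$ is the required homotopy for the first power.

\medskip

{\sc Step 1: The Koszul complex.}
Let $y_1,\ldots,y_n$ be a transcendence basis of $K$. The Koszul complex of the elements $1\otimes y_i-y_i\otimes1$ resolves $K$. For the trivial connection, $\at^n$ sends its top generator to $\pm n!\,dy_1\wedge\cdots\wedge dy_n$. Hence, under the standard identification
\[
\Ext^n_A(K,K)=\Ext^n_A(K,A)=\Hom_K(\Omega^n_K,K),
\]
the class $\at^n_K$ is $\pm n!$ times the inclusion $\Omega^n_K\subseteq\bigwedge^n\CE_X$.

\medskip

{\sc Step 2: The tower.}
The generic fibre of a thin object $E$ is a direct sum of shifted $K$-lines. Each of these lines $\ell$ is the space of rational sections of a line bundle $\CH^j(E)^{\vee\vee}$. It carries the connection
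\[
\nabla s=s\otimes[\dv s],\qquad0\neq s\in\ell.
\]
This is additive and satisfies the Leibniz rule, because $\nabla(fs)=s\otimes(df+f[\dv s])$.

\smallskip

The cone $Q_i$ therefore localises to a graded free $A$-module $V_i$ with zero differential. It is a direct sum of modules $(\ell'\otimes_\kk\ell)\otimes_{K\otimes K}A$ of rank one, and we endow these with the $\partial$-connection induced by $1\otimes\nabla$. Forming iterated mapping cones, we represent the localisation of $C_n$ by a complex
\[
V=V_0\oplus\cdots\oplus V_n\quad\mbox{with}\quad\delta(V_i)\subseteq V_0\oplus\cdots\oplus V_{i-1}.
\]
Up to sign, the component $\delta_i\colon V_i\to V_{i-1}$ is the localisation of the global morphism $Q_i\to C_{i-1}[1]\to Q_{i-1}[1]$. By the K\"unneth formula, the components of the latter are sums of external products of morphisms between shifts of thin objects. Morphisms of thin objects induce morphisms of the associated line bundles. Thus each matrix entry of $\delta_i$ is a finite sum of tensors $a\otimes b$, where $a$ and $b$ are nonzero morphisms of line bundles defined on all of $X$. For such a tensor,
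\[
[\nabla,a\otimes b]=(a\otimes b)\otimes[\dv b].
\]
We have no such control over the other components of $\delta$. However, $[\nabla,\delta]$ lowers the index $i$ by at least one, so these components do not contribute to its $n$-th power. Up to sign, $\at^n_V$ is the composition of the projection $V\to V_n$, the product $[\nabla,\delta_1]\cdots[\nabla,\delta_n]$, and the inclusion of $V_0$.

\medskip

{\sc Step 3: Comparison.}
Choose morphisms $\CO_\Delta\to C_n\to\CO_\Delta$ whose composition is the identity. They induce $\sigma\colon\CO_\Delta\to Q_n$ and $\tau\colon Q_0\to\CO_\Delta$. By naturality, we have
\begin{equation}
\label{eq:Compare}
\at^n_K=\pm\,\tau\circ[\nabla,\delta_1]\circ\cdots\circ[\nabla,\delta_n]\circ\sigma
\end{equation}
after localising. By adjunction and duality for the diagonal embedding, the components of $\tau$ and $\sigma$ at a summand $E'\boxtimes E$ are morphisms
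\[
E'\otimes^{\mathrm L}E\to\CO_X\quad\mbox{and}\quad\CO_X\to E'\otimes^{\mathrm L}E\otimes\omega_X^{-1}[-n].
\]
At the generic point, their entries lie in lines of the form $(\ell'\otimes_K\ell)^{-1}$ and $\ell'\otimes_K\ell\otimes_K(\Omega^n_K)^{-1}$, respectively. These entries are regular sections of the corresponding line bundles. To see this, localise at a prime divisor of $X$. Over a discrete valuation ring, every bounded complex is the sum of its shifted cohomology modules. So, modulo torsion, the cohomology of $E'\otimes^{\mathrm L}E$ is the sum of the modules $\CH^i(E')^{\vee\vee}\otimes\CH^j(E)^{\vee\vee}$, which proves regularity in codimension one.

\smallskip

Multiplying out the matrices in~\eqref{eq:Compare}, we obtain a finite sum of terms
\begin{equation}
\label{eq:Term}
\pm\,(\tau_0\cdot a_1b_1\cdots a_nb_n\cdot\sigma_0)\otimes[\dv b_1]\wedge\cdots\wedge[\dv b_n],
\end{equation}
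where $\tau_0$ and $\sigma_0$ are nonzero entries of $\tau$ and $\sigma$. All factors in the bracket are regular sections, and their product is a section of $\omega_X^{-1}$. The product is thus a regular multivector whose divisor contains every $\dv b_i$. Expanding the $\dv b_i$ into prime components and dividing by $\pm n!$ yields a Jacobian decomposition.
\end{proof}

\begin{remark}
\label{rem:Limits}
If $X$ is projective and $n\geq1$, the left-hand side of~\eqref{eq:Derived} is nonzero by Lemma~\ref{lem:Basic}\,(i). So some anticanonical divisor has at least $n+1$ components. On the six-dimensional variety of complete flags in $\kk^4$, an anticanonical divisor has at most six components. This variety therefore has no Beilinson tower, although, being an iterated projective bundle, it has a full exceptional sequence of line bundles.
\end{remark}

\section{Jacobian decompositions on Mori fibre spaces}
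\label{sec:MFS}

\subsection{The generic fibre}
The following lemma is akin to the characterisations of toric varieties in~\cite{BMSZ} and~\cite{Win}. It assumes nothing about the singularities of the pair, so we give a direct proof. Here the Euler space $\CE_Y$ is formed over the ground field $L$.

\begin{lemma}
\label{lem:Torus}
Let $Y$ be a projective variety of dimension $m\geq1$ over a field $L$ of characteristic $0$ with $\Cl(Y)_\Q\cong\Q$. Let $D_0,\ldots,D_m$ be prime components of an effective anticanonical divisor such that $[D_0],\ldots,[D_m]$ are linearly independent in $\CE_Y$. Put $D=\sum D_i$. Then there are rational functions $u_1,\ldots,u_m$ such that
\begin{enumerate}
\item $Y\setminus D=\Spec L[u_1^{\pm1},\ldots,u_m^{\pm1}]$;
\item the form $\beta=\dlog u_1\wedge\cdots\wedge\dlog u_m$ has divisor $-D$;
\item each space $H^0(Y,\CO_Y(\sum b_iD_i))$ with $b\in\Z^{m+1}$ is spanned by Laurent monomials in the $u_j$.
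\end{enumerate}
Any functions whose divisors form a basis of the group of principal divisors supported on $D$ have these properties.
\end{lemma}

\begin{proof}
Since $\Cl(Y)_\Q\cong\Q$, a multiple of $D$ is ample and $Y\setminus D$ is affine. For the same reason, the principal divisors supported on $D$ form a lattice of rank $m$. Let $\dv u_1,\ldots,\dv u_m$ be a basis. The forms $\dlog u_j=[\dv u_j]$ are linearly independent over $L(Y)$ by assumption, so $\beta\neq0$.

\smallskip

The form $\beta$ has at most simple poles, all of them along $D$. So $\dv\beta+D$ is effective. Its negative is linearly equivalent to $-K_Y-D$ and hence to an effective divisor. It is therefore zero, which proves (ii).

\medskip

Consequently, the $\dlog u_j$ form a basis of $\Omega^1_Y(\log D)$ at every point of codimension one. The dual derivations $\theta_1,\ldots,\theta_m$ are thus regular in codimension one and tangent to $D$. They commute, and they preserve each of the finite-dimensional spaces in (iii). The union of these spaces is $\CO(Y\setminus D)$. To prove (i) and (iii), it suffices to show that the $\theta_j$ are simultaneously diagonalisable on this ring, with the Laurent monomials as eigenvectors.

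\smallskip

Let $y$ be a common eigenvector over $\bar L$, so that $\dlog y=\sum\lambda_j\dlog u_j$ with $\lambda\in\bar L^m$. Taking residues along all prime divisors gives $\dv y=\sum\lambda_j\dv u_j$, whence $\lambda\in\Q^m$. The eigenspace is therefore defined over $L$, and we may take $y\in L(Y)$. By the choice of the $u_j$, we now have $\lambda\in\Z^m$ and $y\in L^*u^\lambda$. So the common eigenspaces are the lines $Lu^\lambda$.

\smallskip

If a generalised eigenspace were larger than $Lu^\lambda$, it would contain an element $y'$ with $(\theta_j-\lambda_j)y'=c_ju^\lambda$ for constants $c_j\in L$, not all zero. Then
\[
d(y'/u^\lambda)=\sum c_j\dlog u_j.
\]
An exact form with logarithmic poles has zero residues, so $\sum c_j\dv u_j=0$. This contradicts the independence of the $\dv u_j$.
\end{proof}

\subsection{Descent to the base}

\begin{proposition}
\label{prop:Base}
Let $\pi\colon X\to Z$ be as in Theorem~\ref{thm:MMP}, with function fields $L\subset K$ and relative dimension $m$. Assume that $X$ has a Jacobian decomposition~\eqref{eq:Jac}. Then $Z$ has a Jacobian decomposition in which each multivector has the form
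\[
\eta\mapsto a\cdot\nu_c(\dlog v_1\wedge\cdots\wedge\dlog v_m\wedge\eta)
\]
for some $a\in\Q^*$, some index $c$, and functions $v_j$ with $K=L(v_1,\ldots,v_m)$.
\end{proposition}

\begin{proof}
Let $Y$ be the generic fibre. We shall write the identity~\eqref{eq:Derived} in homogeneous coordinates on $Y$ and evaluate it at the origin.

\medskip

{\sc Step 1: Finding a torus.}
By Remark~\ref{rem:Vertical}, the sequence
\[
0\to\Cl(Z)_\Q\to\Cl(X)_\Q\to\Cl(Y)_\Q\to0
\]
is exact. Together with the corresponding sequence of differentials and~\eqref{eq:Euler}, it gives an exact sequence
\[
0\to K\otimes_L\CE_Z\to\CE_X\to\CE_Y\to0,\qquad\dim_K\CE_Y=m+1.
\]
Consider the induced projection
\[
\textstyle\bigwedge^{n+1}\CE_X\to\bigwedge^{n-m}(K\otimes_L\CE_Z)\otimes\bigwedge^{m+1}\CE_Y.
\]
A nonzero decomposable vector has nonzero image if and only if the span of its factors surjects onto $\CE_Y$. For the left-hand side of~\eqref{eq:Derived}, this span is $\Omega_K\oplus K[\dv\omega]$. It surjects onto $\CE_Y$ since $w(K_X)\neq0$. Hence the same is true for some term on the right-hand side. Among its prime divisors we find $D_0,\ldots,D_m$ whose classes in $\CE_Y$ are linearly independent. They are necessarily horizontal, and Lemma~\ref{lem:Torus} applies to their restrictions to $Y$. Let $u_1,\ldots,u_m$ be as in that lemma, and regard $\beta=\dlog u_1\wedge\cdots\wedge\dlog u_m$ as an element of $\Omega^m_K$.

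\medskip

{\sc Step 2: Homogeneous coordinates.}
Take variables $x_0,\ldots,x_m$ of degrees $w_i:=w(D_i)>0$, and embed $K=L(u_1,\ldots,u_m)$ into $L(x):=L(x_0,\ldots,x_m)$ by
\[
u_j\mapsto\prod_ix_i^{\ord_{D_i}u_j}.
\]
A torus has trivial class group, so every divisor $E$ on $Y$ can be written as $\dv g+\sum b_iD_i$. We put $p_E:=g\,x^b$. This is well defined and multiplicative in $E$ up to factors in $L^*$. If $E$ is effective, Lemma~\ref{lem:Torus}\,(iii) shows that $p_E$ is a homogeneous polynomial of degree $w(E)$. For a prime divisor $P$ of $X$ we write $p_P$ for $p_{P|_Y}$. Thus $p_P(0)=0$ if $P$ is horizontal, and we take $p_P=1$ if $P$ is vertical.

\smallskip

The matrix $(\ord_{D_i}u_j)$ has rank $m$. We can therefore add vertical $\Q$-divisors to the $D_i$ and obtain $\Q$-divisors $D_i'$ with
\[
\dv u_j=\sum_i(\ord_{D_i}u_j)\,D_i'\quad\mbox{on $X$, for all }j.
\]
Let
\[
\CE':=\big(L(x)\otimes_L\CE_Z\big)\oplus\bigoplus_iL(x)\,dx_i.
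\]
This space contains $\Omega_{L(x)/\kk}$ and hence $\Omega_K$. We extend the inclusion of $\Omega_K$ to a $K$-linear map
\[
\varphi\colon\CE_X\to\CE',\qquad\varphi[D_i']=\dlog x_i,\quad\varphi[\pi^*B]=[B].
\]
To check that $\varphi$ is well defined, note first that principal divisors, the $D_i'$ and pullbacks span $\Div(X)_\Q$. Suppose that $\dv g+\sum b_iD'_i+\pi^*B=0$. Then $g$ is a unit on the torus, so $g=\gamma u^\lambda$ with $\gamma\in L^*$. It follows that $u^\lambda=x^{-b}$ and $B=-\dv\gamma$, whence $\dlog g+\sum b_i\dlog x_i+[B]=0$ in $\CE'$, as required.

\smallskip

For every prime divisor $P$ of $X$ there is now a $\Q$-divisor $B_P$ on $Z$ with
\begin{equation}
\label{eq:Poly}
p_P\cdot\varphi[P]=dp_P+p_P\,[B_P].
\end{equation}
This expression is polynomial in $x$. If $P$ is horizontal, its value at $x=0$ is $\sum_i\frac{\partial p_P}{\partial x_i}(0)\,dx_i$. If $P=\frac1e\pi^*Q$ is vertical, it equals $\frac1e[Q]$.

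\medskip

{\sc Step 3: Evaluation at the origin.}
Fix a nonzero top form $\eta$ on $Z$ and take $\omega=\beta\wedge\eta$ in~\eqref{eq:Derived}. We apply $\varphi$ to both sides and multiply by $\mathbf x:=x_0\cdots x_m$. Write $d\mathbf x$ for $dx_0\wedge\cdots\wedge dx_m$, and let $\iota$ be the contraction with $\sum w_ix_i\,\partial/\partial x_i$.

\smallskip

The $\dlog u_j$ form a basis of the kernel of $\iota$ on the $\Q$-span of the $\dlog x_i$. Hence
\[
\mathbf x\,\beta=\kappa\,\iota(d\mathbf x)\quad\mbox{for some }\kappa\in\Q^*.
\]
By Lemma~\ref{lem:Torus}\,(ii), $-\dv\omega=\sum D_i'+\pi^*B$ for some $\Q$-divisor $B$. The left-hand side of~\eqref{eq:Derived} thus becomes
\[
\kappa\,\Big(\sum w_i\Big)\,d\mathbf x\wedge\eta+\kappa\,[B]\wedge\iota(d\mathbf x)\wedge\eta.
\]
The second summand vanishes at $x=0$.

\smallskip

On $Y$, the function $\nu_s(\omega)$ has divisor $(\dv\nu_s)|_Y-\sum D_i$. Therefore
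\begin{equation}
\label{eq:Factor}
\mathbf x\cdot\nu_s(\omega)=\gamma_s\prod_Pp_P^{\,\ord_P\nu_s}\quad\mbox{for some }\gamma_s\in L^*.
\end{equation}
By~\eqref{eq:Poly}, each term on the right-hand side of~\eqref{eq:Derived} becomes polynomial in $x$. It vanishes at $x=0$ unless every horizontal component of $\dv\nu_s$ has multiplicity one and occurs among the $P_{s,i}$. In that case its value at $x=0$ contains one factor linear in the $dx_i$ for each horizontal component. So it can contribute to the coefficient of $d\mathbf x$ only if, after renumbering, the horizontal part of $\dv\nu_s$ is $P_{s,0}+\cdots+P_{s,m}$ and
\[
J_s:=\det\Big(\frac{\partial p_{P_{s,i}}}{\partial x_j}(0)\Big)_{0\leq i,j\leq m}\neq0.
\]
Call such an index $s$ {\em good}, and put $Q_{s,i}=\pi(P_{s,i})$ for $i>m$. Comparing the coefficients of $d\mathbf x$ at the origin, we find
\begin{equation}
\label{eq:BaseId}
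\eta=\sum_{s\text{ good}}a_s'\,\gamma_sJ_s\,[Q_{s,m+1}]\wedge\cdots\wedge[Q_{s,n}]
\end{equation}
in $\bigwedge^{n-m}\CE_Z$, with $a_s'\in\Q^*$.

\medskip

{\sc Step 4: Regularity.}
Fix a good index $s$, and abbreviate $P_i=P_{s,i}$ and $p_i=p_{P_i}$ for $0\leq i\leq m$. Both $\sum P_i$ and $\sum D_i$ are anticanonical on $Y$. The Jacobian determinant of $p_0,\ldots,p_m$ is thus homogeneous of degree zero, so it equals its value $J_s$ at the origin.

\smallskip

Let $v_1,\ldots,v_m\in K^*$ be functions whose divisors on $Y$ form a basis of the principal divisors supported on $\sum P_i$. Up to factors in $L^*$, they are Laurent monomials of degree zero in the $p_i$. For some $\kappa'\in\Q^*$ we therefore have the following equalities of forms over $L$:
\[
\dlog v_1\wedge\cdots\wedge\dlog v_m=\kappa'\,\iota(\dlog p_0\wedge\cdots\wedge\dlog p_m)
=\frac{\kappa'}{\kappa}\cdot\frac{J_s\,\mathbf x}{p_0\cdots p_m}\,\beta.
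\]
In particular, this form is nonzero. So the span of $[P_0],\ldots,[P_m]$ in $\CE_Y$ contains $\Omega_{K/L}$. It also surjects onto $K\otimes\Cl(Y)$, so these $m+1$ classes form a basis of $\CE_Y$. Lemma~\ref{lem:Torus} now shows that $K=L(v_1,\ldots,v_m)$. Moreover, \eqref{eq:Factor} gives
\[
\nu_s(\dlog v_1\wedge\cdots\wedge\dlog v_m\wedge\eta)=\frac{\kappa'}{\kappa}\,\gamma_sJ_s\in L^*.
\]
As a function of $\eta$, the left-hand side is thus a multivector $\mu_s$ on $Z$. By Remark~\ref{rem:Vertical} and Lemma~\ref{lem:Descent}, $\mu_s$ is regular and vanishes along the distinct prime divisors $Q_{s,m+1},\ldots,Q_{s,n}$. The coefficient in~\eqref{eq:BaseId} is a nonzero rational multiple of $\mu_s(\eta)$, so~\eqref{eq:BaseId} is a Jacobian decomposition of the required form.
\end{proof}

\subsection{Rationality}

\begin{theorem}
\label{thm:Main}
Let $X$ be a projective $\Q$-factorial klt variety of dimension $n$ with a Jacobian decomposition~\eqref{eq:Jac}. Then there are an index $c$ and functions $u_1,\ldots,u_n$ with
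\[
\kk(X)=\kk(u_1,\ldots,u_n)\quad\mbox{and}\quad\nu_c(\dlog u_1\wedge\cdots\wedge\dlog u_n)\in\kk^*.
\]
\end{theorem}

\begin{proof}
We argue by induction on $n$. If $n=0$, then $X=\Spec\kk$ and there is nothing to show. Let $n\geq1$. By Lemma~\ref{lem:Basic}\,(i), Theorem~\ref{thm:MMP} applies to $X$. The assertion only involves the function field and the multivectors. By Lemma~\ref{lem:Basic}\,(ii), we may therefore assume that $X$ is itself a Mori fibre space $\pi\colon X\to Z$ of relative dimension $m\geq1$.

\smallskip

The base $Z$ is projective, $\Q$-factorial and klt, and it has the Jacobian decomposition of Proposition~\ref{prop:Base}. By induction, $\kk(Z)=\kk(z_1,\ldots,z_{n-m})$, and one of the multivectors of this decomposition takes a nonzero constant value on $\dlog z_1\wedge\cdots\wedge\dlog z_{n-m}$. With the index $c$ and the functions $v_j$ belonging to this multivector, we may take
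\[
(u_1,\ldots,u_n)=(v_1,\ldots,v_m,z_1,\ldots,z_{n-m}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~A and~B]
Let $X$ be smooth and projective with a Beilinson tower. By Proposition~\ref{prop:TowerJac}, we can apply Theorem~\ref{thm:Main}. The form $\dlog u_1\wedge\cdots\wedge\dlog u_n$ has divisor $-\dv\nu_c\leq0$, which proves Theorem~B. Theorem~A follows by Proposition~\ref{prop:SeqTower}.
\end{proof}

\section{Splitting noncommutative crepant resolutions}
\label{sec:NCCR}
Let $R$ be as in Theorem~C, of dimension $n+1$, and put $X=\Proj R$ and $L=\kk(X)$. After rescaling the grading, the fraction field of $R$ is $K=L(t)$ with $t$ homogeneous of degree one. Let $U$ be the smooth locus of $\Spec R$ with the vertex removed, and let $\pi\colon U\to X$ be the projection. Since $\CO(U)=R$, the units on $U$ are constant.

\medskip

We recall from~\cite{Dem} that the homogeneous prime divisors $P$ of $U$ correspond bijectively to the prime divisors $Q$ of $X$, with $\pi^*Q=e_QP$ for integers $e_Q\geq1$. Furthermore, $\dv t=\pi^*H$ for an ample $\Q$-divisor $H$. A function whose divisor is homogeneous is itself homogeneous, so the kernel of $\Cl(X)_\Q\to\Cl(U)_\Q$ is $\Q H$. As $[\pi^*H]=\dlog t$ does not lie in $K\otimes_L\Omega_L$, the sequence~\eqref{eq:Euler} shows that
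\begin{equation}
\label{eq:Inj}
\pi^*\colon K\otimes_L\CE_X\to\CE_U\quad\mbox{is injective.}
\end{equation}

\begin{proof}[Proof of Theorem~C]
Let $\Lambda=\End_R(\bigoplus I_a)$ be the given resolution; its global dimension is $n+1$~\cite{VdB}. Every divisor class of $R$ is homogeneous, so we may take the $I_a$ to be homogeneous fractional ideals. The graded simple $\Lambda^e$-modules are tensor products $S\otimes S'$ of graded simple one-sided modules, and
\[
\Tor_i^{\Lambda^e}(\Lambda,S\otimes S')=\Tor_i^\Lambda(S',S)=0\quad\mbox{for }i>n+1.
\]
Hence the minimal graded bimodule resolution of $\Lambda$ has length at most $n+1$. Over $U$, the algebra $\Lambda$ is the endomorphism algebra of a vector bundle. By Morita equivalence, the resolution becomes a resolution of $\CO_\Delta$ on $U\times U$ by direct sums of the line bundles $I_a^{-1}\boxtimes I_b$. So $U$ has a Beilinson tower, and Proposition~\ref{prop:TowerJac} gives a Jacobian decomposition of $U$.

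\medskip

The expression~\eqref{eq:Term} is linear in each of the sections $\tau_0$, $a_i$, $b_i$ and $\sigma_0$. These lie in graded $R$-modules, so we may assume that they are all homogeneous. Then the multivectors $\nu_c$ and the prime divisors $D_{c,i}$ are homogeneous. Take $\omega=\dlog t\wedge\eta$ in~\eqref{eq:Jac}, where $\eta\neq0$ is a top form on $X$. Each coefficient $\nu_c(\omega)$ lies in $Lt^j$ for some $j\in\Z$. By~\eqref{eq:Inj}, we may keep only the terms with $j=0$. This gives an identity
\[
[H]\wedge\eta=\sum_c\mu_c(\eta)\,[Q_{c,1}]\wedge\cdots\wedge[Q_{c,n+1}]
\]
in $\bigwedge^{n+1}\CE_X$. Here $Q_{c,i}$ corresponds to $D_{c,i}$, and $\mu_c(\eta)$ is a nonzero rational multiple of $\nu_c(\dlog t\wedge\eta)$. By Lemma~\ref{lem:Descent}, $\mu_c$ is regular and vanishes along each $Q_{c,i}$.

\smallskip

Choose a linear form on $\Cl(X)_\Q$ with value $1$ on $H$. It induces a linear form on $\CE_X$ which vanishes on $\Omega_L$. Contracting the identity above with this form yields a Jacobian decomposition of $X$.

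\medskip

Finally, $R$ has rational singularities by Stafford and Van den Bergh~\cite{SV}. Being Gorenstein, it has canonical singularities. The quotient $X$ therefore admits a klt boundary~\cite{BGLM}, and hence a small projective $\Q$-factorialisation $X'\to X$ with $X'$ klt~\cite[Corollary 1.4.3]{BCHM}. As $X'$ and $X$ have the same prime divisors, $X'$ has a Jacobian decomposition. By Theorem~\ref{thm:Main}, the field $L$ is purely transcendental over $\kk$, and so is $K=L(t)$.
\end{proof}

\end{document}
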